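\documentclass{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{hypzero}{Hypothesis (H0)}
\newtheorem*{hypone}{Hypothesis (H1)}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title[Chaos without noise]{Chaos without noise: positive entropy for all large parameters in a perturbed standard family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

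\begin{abstract}
We construct a smooth conservative diffeomorphism $g$ of the torus, arbitrarily close to the identity, with the following property. For every real-analytic conservative map $f$, the integrated Lyapunov exponents of $f\circ g$ are determined, up to an explicit error, by an explicit finite number of iterates. In particular, they are continuous along every analytic family. For the standard family $S_K$, the map $S_K\circ g$ has metric entropy close to $\log(K/2)$ for \emph{every} large $K$, with no noise and no exclusion of parameters. The corresponding result holds for coupled standard maps with any number of degrees of freedom. Moreover, every smooth conservative torus diffeomorphism with positive entropy is a limit of diffeomorphisms whose entropy stays positive under all small analytic deformations.
\end{abstract}

\maketitle

\section{Introduction and motivation}

A map that stretches strongly on most of its phase space is expected to have a positive Lyapunov exponent. The obstacle to a proof is that a typical orbit keeps returning to the small region where the stretching fails, and a single visit may undo all the growth accumulated before.

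Noise removes this obstacle. Lamb, Tenaglia and Turaev \cite{LTT1} showed that predominantly expanding circle maps, such as $x\mapsto L\sin(2\pi x)+a$, have a positive exponent and abundant random horseshoes once enough noise is added. They later treated general nonuniformly expanding maps with diffusive noise \cite{LTT2}. The area-preserving counterpart of their example is the standard map
\[
S_K(x,y)=\Big(2x-y+\frac{K}{2\pi}\sin(2\pi x),\ x\Big),\qquad (x,y)\in\T^2 .
\]
For its noisy version, Blumenthal, Xue and Young \cite{BXY} obtained an exponent of order $\log K$, and Tenaglia \cite{Ten} constructed horseshoes that shadow typical orbits; see also \cite{BXYang,DLG}. All these results use new randomness at every iterate.

Behind them lies a question about deterministic dynamics: is the chaos still there when the noise is switched off? For $S_K$, Chirikov \cite{Chi} predicted that the entropy $h$ with respect to area is close to $\log(K/2)$ when $K$ is large. Sinai \cite{Sin} conjectured that it is positive for a set of parameters of positive measure. In this paper we show that both predictions hold after one arbitrarily small smooth change of the family, and that no large parameter has to be excluded. The following is a special case of our results.

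\begin{theorem}\label{thm:standard}
Let $\eta>0$, and let $\mathcal U$ be a neighbourhood of the identity in the group of area-preserving $C^\infty$ diffeomorphisms of $\T^2$. There exist $g\in\mathcal U$ and $K_0$ such that $h(S_K\circ g)$ is a continuous function of $K\in\R$ and, for every $K\ge K_0$:
\begin{itemize}
\item[(i)] $\big|h(S_K\circ g)-\log (K/2)\big|\le\eta$;
\item[(ii)] the top Lyapunov exponent of $S_K\circ g$ is at least $\frac12\log K$ on a set of area at least $1-\eta$, and horseshoes accumulate at almost every point of this set.
\end{itemize}
\end{theorem}

The closest earlier result is due to Berger and Turaev \cite{BT}. They proved that an area-preserving surface diffeomorphism with a non-hyperbolic periodic point is a $C^\infty$ limit of maps with positive entropy. Their perturbation is tailored to one map and creates a small chaotic island. In Theorem \ref{thm:standard}, one perturbation serves all large parameters, the chaotic set fills most of the torus, and the entropy has the predicted value. For $S_K$ itself, Duarte \cite{Dua} found plenty of elliptic islands at generic large parameters, and Gorodetski \cite{Gor} found a chaotic set of full Hausdorff dimension. The maps $S_K\circ g$ are homotopic to a Dehn twist, so they are not Anosov. By the Ma\~n\'e--Bochi theorem \cite{Boc}, each of them is a $C^1$ limit of maps with zero entropy.

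The diffeomorphism $g$ has nothing to do with the standard map. Our main result, Theorem \ref{thm:main}, holds on tori of any dimension $d\ge2$, for volume-preserving and for symplectic maps. It provides one $g$ such that the finite-time exponents of $f\circ g$ converge at an explicit rate for \emph{all} analytic $f$. It has three consequences:
\begin{enumerate}
\item the integrated exponents of $f_a\circ g$ are continuous along every analytic family $f_a$;
\item Theorem \ref{thm:standard} extends to coupled standard maps with any non-degenerate analytic potential;
\item any smooth conservative map with positive entropy can be approximated by maps whose entropy remains positive under small analytic deformations.
\end{enumerate}

The map $g$ is chosen at random, but only once, and the resulting dynamics are deterministic. It is not analytic, and it is not a change of the potential alone. The threshold $K_0$ depends on $\mathcal U$, so we make no claim about the case $g=\id$.

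Several ingredients have predecessors. Ledrappier and Young \cite{LY} used randomness in the derivative to stabilize Lyapunov exponents. Chan \cite{Cha} used random variations at many scales for quasi-periodic Schr\"odinger operators, where the base dynamics is a fixed rotation. Goldstein and Schlag \cite{GS} deduced continuity of exponents from a rate of convergence. When the dynamics itself is perturbed, close returns of orbits are the main difficulty, as in the work of Kaloshin and Hunt \cite{KH}. Our main new step is to prove that stretches of orbit that consist of very close returns almost never expand.

Section \ref{sec:statement} contains the statements and an outline of the proof. In Section \ref{sec:random} we study the random diffeomorphism and introduce isolated times. Section \ref{sec:volume} estimates the measure of repetitive orbits. The main theorem is proved in Section \ref{sec:main}, and the approximation theorem in Section \ref{sec:approx}. Section \ref{sec:standard} treats coupled standard maps and proves Theorem \ref{thm:standard}.

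\section{Statement of the results}\label{sec:statement}

\subsection{Hypotheses and main result}

Let $\T^d=\R^d/\Z^d$ with $d\ge2$. We write $|x-y|$ for the distance given by the maximum norm, and $\|\cdot\|$ for Euclidean and operator norms. Fix $\GG=\mathrm{SL}(d,\R)$ or, for even $d$, $\GG=\mathrm{Sp}(d,\R)$, and let $\mathfrak g$ be its Lie algebra. A map $f$ is \emph{conservative} if it is a $C^\infty$ diffeomorphism of $\T^d$ and $Df(x)\in\GG$ for all $x$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $d$.

Let $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ be the Lyapunov exponents of $f$. For $1\le k<d$, put $N_k(A)=\log\|\wedge^kA\|$ and
\[
\Lambda_k^{(n)}(f)=\frac1n\int N_k(Df^n(x))\,dx,\qquad
\Lambda_k(f)=\int(\lambda_1+\dots+\lambda_k)\,dx .
\]
Then $\Lambda_k=\lim_n\Lambda_k^{(n)}=\inf_n\Lambda_k^{(n)}$. By Pesin's formula \cite{Pes}, the entropy $h(f)$ of Lebesgue measure is the integral of the sum of the positive exponents. Thus $h>0$ if and only if $\Lambda_1>0$, and $h=\Lambda_{d/2}$ in the symplectic case. Since $N_k(A^{-1})=N_{d-k}(A)$ on $\GG$, for $A,A'\in\GG$ we have
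\begin{equation}\label{eq:N}
N_k(A)\ge0,\qquad |N_k(AA')-N_k(A)|,\ |N_k(A'A)-N_k(A)|\le d\log\|A'\| .
\end{equation}

We now construct $g$. Fix a function $\chi$ on $\R^d$ that equals $1$ on $[-2,2]^d$, is supported in $(-3,3)^d$, and satisfies $\|D^r\chi\|\le (Cr)^{2r}$ for all $r\ge 1$. For $t=(T,b)\in\mathfrak g\times\R^d$, define a vector field $Y_t$ as follows. In the symplectic case, take the Hamiltonian of $y\mapsto Ty+b$ that vanishes at $0$, multiply it by $\chi$, and let $Y_t$ be the resulting Hamiltonian field. In the volume-preserving case, set
\[
(Y_t)_i=\sum_l\partial_l\big(\chi\cdot(Z_iy_l-Z_ly_i)\big),\qquad Z=\frac{Ty}{d}+\frac{b}{d-1}.
\]
In both cases $DY_t\in\mathfrak g$ everywhere, and $Y_t(y)=Ty+b$ on $[-2,2]^d$.

Choose integers $u\ge4$ and $j_0\ge j_*$, where $j_*$ is a large constant that depends only on $d$. For $j\ge j_0$, define
\[
u_{j_0}=u,\qquad u_{j+1}=2^{j+1}u_j,\qquad \delta_j=2^{-u_j},\qquad \sigma_j=\delta_j^{\,2^j}=\sqrt{\delta_{j+1}} .
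\]

\begin{definition}\label{def:g}
A \emph{cell of level $j$} is a pair $q=(j,w)$ with $w\in\delta_j\Z^d/\Z^d$. The parameters $t_q$ are independent and uniformly distributed in $\{(T,b):\|T\|\le1,\ \|b\|\le1\}$. Let $g_q$ be the time-one map of the field $\sigma_jY_{t_q}((x-w)/\delta_j)$. Divide the cells of level $j$ into $8^d$ classes according to $w/\delta_j \bmod 8$. Within a class the supports are disjoint. Let $G_j$ be the composition of all the $g_q$ of level $j$, class by class in a fixed order, and set
\[
g=\lim_{j\to\infty}G_{j_0}\circ G_{j_0+1}\circ\dots\circ G_j .
\]
\end{definition}

By Lemma \ref{lem:derivatives}, for all values of the parameters the map $g$ is conservative and
\begin{equation}\label{eq:small}
\|g-\id\|_{C^r}\le C_r\,2^{-u(2^{j_0}-r)}\qquad\text{for } r<2^{j_0}.
\end{equation}
We make two hypotheses, on a map $f$, a number $B\ge1$ and an integer $J$.

\begin{hypzero}
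The map $f$ is conservative, and $\|D^rf\|\le(2^Br)^r$ for all $r\ge1$.
\end{hypzero}

Every real-analytic conservative map satisfies (H0) for some $B$. An \emph{analytic family} is a family of conservative maps $f_a$, with finitely many real parameters, such that $(a,x)\mapsto f_a(x)$ is real-analytic. Along such a family, $B$ can be chosen locally bounded. The second hypothesis holds for all large $J$.

\begin{hypone}
$J\ge3j_0$ and $u_{\lfloor J/3\rfloor}\ge B$.
\end{hypone}

Put $L=L(f)=4d\max\big(\sup\|Df\|,\sup\|Df^{-1}\|\big)$.

\begin{theorem}\label{thm:main}
There is a constant $C_*$, depending only on $d$, such that with probability at least $1-\exp(-2^u)$ the diffeomorphism $g$ has the following property. For all $f,B,J$ that satisfy (H0) and (H1), and all $1\le k<d$,
\begin{equation}\label{eq:main}
0\le\Lambda_k^{(n)}(f\circ g)-\Lambda_k(f\circ g)\le C_*\,2^{-J/5}\log L(f),\qquad\text{where } n=u_{J+2}.
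\end{equation}
\end{theorem}

We call such a $g$ \emph{regularizing}. For fixed $B$, the convergence in \eqref{eq:main} is uniform in $f$, and each $\Lambda_k^{(n)}$ is continuous in the $C^1$ topology. This gives:

\begin{corollary}\label{cor:cont}
If $g$ is regularizing, then $a\mapsto\Lambda_k(f_a\circ g)$ is continuous for every analytic family $f_a$. In particular, the set $\{a: h(f_a\circ g)>0\}$ is open.
\end{corollary}

\subsection{A sketch of the proof of Theorem \ref{thm:main}}

Let $F=f\circ g$. The difference $\Lambda_k^{(n)}-\Lambda_k^{(2n)}$ measures the cancellation between the two halves of an orbit of length $2n$. We choose a level $j$ with $\log(1/\sigma_j)\ll n\ll1/\delta_j$ and argue as follows.
\begin{itemize}
\item Suppose that the orbit visits some cell of level $j$ only once. Given the orbit, the derivative at this visit is still random, and so it rarely allows cancellation (Lemma \ref{lem:cell}). Hence serious cancellation requires an expanding stretch of orbit in which every point has a $\delta_j$-close return.
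\item With high probability, between two visits that are close at level $l+1$ there is a third that is close at level $l$. Going down from level $j$ to level $j/2$, one close return produces about $2^{j/2}$ returns (Proposition \ref{prop:isolated}).
\item A stretch with so many returns is highly repetitive, so it has few possible itineraries. By Yomdin's argument, the expanding orbits with these itineraries have small measure (Proposition \ref{prop:volume}).
\item This bounds the expected value of $\Lambda_k^{(n)}-\Lambda_k^{(2n)}$. Each cell affects few orbits, so this quantity is sharply concentrated. The concentration allows a union bound over all analytic maps $f$.
\end{itemize}

\subsection{Applications}

Let $\Phi:\T^m\to\R$ be real-analytic with $\det D^2\Phi\not\equiv0$. Consider the symplectic maps
\[
S_{K,\Phi}(x,y)=\big(2x-y+K\nabla\Phi(x),\ x\big),\qquad (x,y)\in\T^m\times\T^m .
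\]

\begin{theorem}\label{thm:coupled}
Let $\GG=\mathrm{Sp}(2m,\R)$. There are $C,c>0$ depending on $\Phi$, and $K_1$ depending on $\Phi$ and $j_0$, such that for every regularizing $g$ and every $K\ge\max(K_1,u^{1/c})$,
\[
\Big|h(S_{K,\Phi}\circ g)-m\log K-\int\log|\det D^2\Phi|\,dx\Big|\le C\sup\|Dg-I\|+e^{-c\sqrt{\log K}} .
\]
Moreover, on a set of measure at least $1-C/\log K$, all exponents of $S_{K,\Phi}\circ g$ have absolute value at least $\frac12\log K$.
\end{theorem}

By \eqref{eq:small}, for any prescribed $r$, a perturbation of $C^r$ size $O(2^{-K_0^c})$ is enough to treat all $K\ge K_0$. The next result assumes neither analyticity nor a large parameter.

\begin{theorem}\label{thm:approx}
Let $f$ be conservative and let $\eta>0$. Every $C^\infty$ neighbourhood of $f$ contains a conservative map $f_*$ such that, for all $k$,
\begin{itemize}
\item[(i)] $|\Lambda_k(f_*)-\Lambda_k(f)|<\eta$;
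\item[(ii)] $a\mapsto\Lambda_k(\varphi_a\circ f_*)$ is continuous for every analytic family $\varphi_a$.
\end{itemize}
\end{theorem}

Combining this with the theorem of Berger and Turaev quoted in the introduction, we obtain:

\begin{corollary}
Let $f$ be a conservative map of $\T^2$ with a non-hyperbolic periodic point. Then $f$ is a $C^\infty$ limit of conservative maps $f_*$ with the following property: for every analytic family $\varphi_a$ with $\varphi_0=\id$, we have $h(\varphi_a\circ f_*)>0$ for all small $a$.
\end{corollary}

For example, let $K_*\in[0,4]$. The fixed point $(\frac12,\frac12)$ of $S_{K_*}$ is not hyperbolic. Take $\varphi_a=S_{K_*+a}\circ S_{K_*}^{-1}$. We find that an arbitrarily small perturbation of the standard family has positive entropy on a whole interval of parameters around $K_*$.

\section{Random cells and isolated times}\label{sec:random}

Throughout Sections \ref{sec:random}--\ref{sec:main}, $f$ satisfies (H0) and $F=f\circ g$. We fix $k$ and write $N=N_k$.

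\subsection{Bounds on derivatives}

\begin{lemma}\label{lem:derivatives}
The following statements hold for all values of the parameters.
\begin{itemize}
\item[(i)] The limit in Definition \ref{def:g} exists in $C^\infty$, is conservative, and satisfies \eqref{eq:small}.
\item[(ii)] If $l\ge j_0$, $r<2^{l+1}$ and $B\le u_l$, then $\|D^iF\|\le2^{Cr^4u_l}$ for $1\le i\le r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ be the flow of a time-dependent field $X_s$. Suppose that $\int\|DX_s\|\,ds\le1$ and $\int\|D^iX_s\|\,ds\le W^i$ for $2\le i\le r$, where $W\ge1$. Then
\begin{equation}\label{eq:flow}
\|D^i\varphi\|\le eZ^{i-1}\quad(1\le i\le r),\qquad Z=r^r(eW)^2 .
\end{equation}
Indeed, the equation for $D^i\varphi$ has linear part $DX_s\cdot D^i\varphi$. It has at most $r^r$ other terms, of the form $D^pX_s(D^{i_1}\varphi,\dots,D^{i_p}\varphi)$ with $p\ge2$ and $i_1+\dots+i_p=i$. By induction, each of them has integral at most $(eW)^pZ^{i-p}\le(eW)^2Z^{i-2}$. Gronwall's inequality gives \eqref{eq:flow}.

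Each finite composition $G_{j_0}\circ\dots\circ G_j$ is the flow of a field with
\[
\int\|D^iX_s\|\,ds\le C\,(C(i+1))^{2i}\sum_{j\ge j_0}\delta_j^{\,2^j-i}\qquad(i\ge0).
\]
If $i<2^{j_0}$, the sum is at most $2\delta_{j_0}^{\,2^{j_0}-i}$. Together with \eqref{eq:flow}, this gives \eqref{eq:small}. If $r<2^{l+1}$, we may take $W=Cr^3/\delta_l$, so the derivatives up to order $r$ are at most $2^{Cr^3u_l}$. The compositions therefore converge uniformly and are bounded in every $C^r$, which proves (i). The chain rule gives (ii).
\end{proof}

Setting $t_q=0$ removes the factor $g_q$, so the lemma also applies to any subproduct of $g$. Since $j_*$ is large, all subproducts $H$ satisfy $\|DH-I\|\le\frac1{10}$ and $\|D^2H\|\le1$. In particular, $\|DF^{\pm1}\|\le L$ and $F$ is $L$-Lipschitz.

\subsection{The key property of a cell}

For $q=(j,w)$, let $I_q=\{|x-w|\le\delta_j/2\}$ and $I_q^+=\{|x-w|<4\delta_j\}$. The sets $I_q$ of each level cover the torus. If $x\in I_q$ and $|y-x|>5\delta_j$, then $y\notin I_q^+$.

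We shall use a standard sublevel estimate; see for instance \cite[Section 3]{KM}. Let $\mathcal E$ be a finite-dimensional space of real-analytic functions on a Euclidean space, and let $\mathcal K$ be a closed ball. There are $C,c>0$, depending on $\mathcal E$ and $\mathcal K$, such that
\begin{equation}\label{eq:sublevel}
\Leb\{T\in\mathcal K:|P(T)|\le\tau\sup\nolimits_{\mathcal K}|P|\}\le C\tau^c\qquad\text{for all } P\in\mathcal E\setminus\{0\},\ \tau>0 .
\end{equation}

\begin{lemma}\label{lem:cell}
Let $q=(j,w)$, and fix all parameters other than $t_q$.
\begin{itemize}
\item[(i)] If $x\notin I_q^+$, then the germ of $F$ at $x$ does not depend on $t_q$.
\item[(ii)] If $x\in I_q$, then the law of $F(x)$ has density at most $C\sigma_j^{-d}$.
\item[(iii)] Let $x\in I_q$ and $A\in\GG$, and let $A':\T^d\to\GG$ be measurable. With probability at least $1-\sigma_j$,
\[
N\big(A'(Fx)\,DF(x)\,A\big)\ge N(A'(Fx))+N(A)-C\log(L/\sigma_j).
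\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $F=H\circ g_q\circ H'$, where $H$ and $H'$ do not depend on $t_q$. The map $H'$ involves only levels $\ge j$, so it moves points by at most $C\sigma_j\le\delta_j/10$. This proves (i).

Let $x\in I_q$, and put $y=H'(x)-w$ and $\theta=\sigma_j/\delta_j$. Near $w+y$ the map $g_q$ is affine. With $t_q=(T,b)$, we have
\[
z:=g_q(w+y)=w+e^{\theta T}y+\sigma_j\Big(\int_0^1e^{s\theta T}ds\Big)b .
\]
Hence the pair $(z,T)$ has density at most $C\sigma_j^{-d}$, and $z$ lies in a fixed set of measure at most $C\sigma_j^d$. Since $H$ preserves volume, (ii) follows.

For (iii), it is enough to fix $z$ and show that the exceptional matrices $T$ have measure at most $\sigma_j^2$. Put $A_1=DH'(x)A$ and $A_2=A'(Hz)DH(z)$. The product in question is $A_2e^{\theta T}A_1$. Let $P(T)$ be the squared Hilbert--Schmidt norm of $\wedge^k(A_2e^TA_1)$. It is a polynomial of degree $2k$ in the entries of $e^T$, so it belongs to a fixed finite-dimensional space.

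By the Cartan decomposition of $\GG$, there is $O\in\GG\cap\mathrm{SO}(d)$ such that the singular values of $A_2OA_1$ are the products of the corresponding singular values of $A_2$ and $A_1$. The group $\GG\cap\mathrm{SO}(d)$ is compact and connected. Therefore $O=e^T$ for some $T$ in a fixed ball $\mathcal K$, which we take to contain the unit ball. Thus $\sup_{\mathcal K}P\ge e^{2N(A_1)+2N(A_2)}$. By \eqref{eq:sublevel},
\[
\Leb\big\{\|T\|\le1:\ P(\theta T)\le\tau e^{2N(A_1)+2N(A_2)}\big\}\le C\theta^{-d^2}\tau^c .
\]
This is at most $\sigma_j^2$ when $\tau$ is a sufficiently large fixed power of $\sigma_j$. Now apply \eqref{eq:N} to compare $A_1,A_2$ with $A,A'(Hz)$.
\end{proof}

\subsection{Isolated times and new times}

From here to the end of Section \ref{sec:main}, we fix $j\ge3j_0$ and an integer $n$ with $u_{j+2}\le n<u_{j+3}$. We put
\[
\eps=2^{-j/4},\qquad U=u_{\lfloor j/3\rfloor},\qquad V=u_{\lceil j/2\rceil},
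\]
and assume that $B\le U$. Since $j$ is large, the definition of $u_j$ gives
\begin{equation}\label{eq:scales}
\begin{gathered}
\log L\le CU,\qquad V\ge2^{10j}U,\qquad 2^{10j}V\le n\le2^{j^2}V,\\
\log_2n\le\sqrt V,\qquad \log(1/\sigma_j)\le2^{-j}n .
\end{gathered}
\end{equation}
Only the parameters of levels $\lceil j/2\rceil,\dots,j$ will be treated as random. All others are frozen at arbitrary values. We write $\mathbb P_j$ and $\mathbb E_j$ for the corresponding probability and expectation.

\begin{definition}
Let $x_a=F^a(x)$. A time $a\in[0,n)$ is \emph{isolated} if $|x_a-x_b|>5\delta_j$ for all $b\in[-n,n]$ with $b\ne a$. A time $a\ge0$ is \emph{new} if $|x_a-x_b|>12\cdot2^{-V}$ for all $0\le b<a$.
\end{definition}

\begin{proposition}\label{prop:isolated}
Outside a set of $\mathbb P_j\times\Leb$ measure at most $\eps$, the following hold.
\begin{itemize}
\item[(i)] For every isolated time $a$,
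\[
N\big(DF^{2n}(x_{-n})\big)\ge N\big(DF^{n-a-1}(x_{a+1})\big)+N\big(DF^{n+a}(x_{-n})\big)-C\eps n\log L .
\]
\item[(ii)] If $s\le n$ and none of the times $0,\dots,s-1$ is isolated, then at most $6\eps^2n$ of the times $0,\dots,s$ are new.
\end{itemize}
\end{proposition}

\begin{proof}
Since $F$ preserves volume, for each $a$ the point $x_a$ is uniformly distributed and independent of the parameters. When estimating an event attached to the time $a$, we may therefore fix $y=x_a$.

Choose a cell $q$ of level $j$ with $y\in I_q$, and let $\bar F$ be the map $F$ with $t_q=0$. Suppose that $a$ is isolated. By Lemma \ref{lem:cell}(i), the orbit segments before $y$ and after $F(y)$, together with their derivatives, are those of $\bar F$. Apply Lemma \ref{lem:cell}(iii) with
\[
A=D\bar F^{\,n+a}\big(\bar F^{-(n+a)}y\big),\qquad A'(z)=D\bar F^{\,n-a-1}(z).
\]
By \eqref{eq:scales}, statement (i) fails on a set of measure at most $n\sigma_j\le n2^{-V}$.

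Next let $\lceil j/2\rceil\le l<j$ and $-n\le a<b\le n$. Consider the event
\begin{equation}\label{eq:return}
|x_b-x_a|\le10\delta_{l+1},\qquad |x_p-x_a|>5\delta_l\quad\text{for all } a<p<b .
\end{equation}
Fix $y=x_a$, choose a cell $q$ of level $l$ with $y\in I_q$, and define $\bar F$ as before. On this event $x_b=\bar F^{\,b-a-1}(Fy)$. The map $\bar F$ preserves volume and does not depend on $t_q$. So by Lemma \ref{lem:cell}(ii), the event has probability at most $C\sigma_l^{-d}\delta_{l+1}^d=C\sigma_l^d\le2^{-V}$. We discard all the events \eqref{eq:return}. The total measure discarded is at most $10n^2j2^{-V}\le\eps$.

Suppose now that $a$ is not isolated. We claim that for each $0\le i\le\lfloor j/2\rfloor$ there is an increasing sequence of $2^i+1$ times in $[-n,n]$ with two properties:
\begin{itemize}
\item the corresponding points all lie within $6\delta_{j-i}$ of $x_a$;
\item consecutive points lie within $10\delta_{j-i}$ of each other.
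\end{itemize}
For $i=0$ this follows from the definition. Since no event \eqref{eq:return} occurs, between two consecutive times we can insert a third, whose point lies within $5\delta_{j-i-1}$ of the point at the earlier time. By the triangle inequality, the new sequence has both properties for $i+1$. This proves the claim.

Consequently, the closed ball of radius $6\cdot2^{-V}$ around $x_a$ is visited at least $2^{\lfloor j/2\rfloor}$ times during $[-n,n]$. For distinct new times, these balls are disjoint. Under the assumption in (ii), the number of new times is therefore at most $1+(2n+1)2^{-\lfloor j/2\rfloor}\le6\eps^2n$.
\end{proof}

\section{Volume estimates for repetitive orbits}\label{sec:volume}

This section is deterministic. For $1\le s\le n$, let $\mathcal R_s$ be the set of points $x$ for which at most $6\eps^2n$ of the times $0,\dots,s$ are new.

\begin{proposition}\label{prop:volume}
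For all values of the parameters,
\[
\Leb\Big(\bigcup_{s=1}^n\big\{x\in\mathcal R_s:\ \|DF^s(x)\|\ge L^{\eps n}\big\}\Big)\le\eps .
\]
\end{proposition}

Put $\rho=2^{-2^{3j}U}$. By a \emph{cylinder} we mean a set of the form
\[
\mathcal B=\{x:\ |F^a(x)-y_a|\le\rho\ \text{ for }0\le a\le s\},\qquad y_0,\dots,y_s\in\T^d .
\]
The first lemma is a compression argument, in the spirit of \cite{ZL,OW}.

\begin{lemma}\label{lem:code}
The set $\mathcal R_s$ is covered by at most $L^{\eps n/5}$ cylinders.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor V/(4\log_2L)\rfloor$. Given $x\in\mathcal R_s$, we define points $y_a\in\rho\Z^d/\Z^d$ from left to right. Let $a\le s$ be the first time for which $y_a$ is not yet defined.
\begin{itemize}
\item If $a$ is new, we \emph{record}: let $y_a$ be a grid point nearest to $x_a$.
\item Otherwise we \emph{copy}: choose $0\le b<a$ with $|x_a-x_b|\le12\cdot2^{-V}$, and set successively $y_{a+i}=y_{b+i}$ for $0\le i<\ell$, stopping if time $s$ is reached.
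\end{itemize}
In the second case $|x_{a+i}-x_{b+i}|\le12L^{\ell}2^{-V}\le2^{-V/2}$. By induction and \eqref{eq:scales},
\[
|x_a-y_a|\le\rho/2+a2^{-V/2}\le\rho\qquad(0\le a\le s).
\]
So $x$ belongs to the cylinder defined by $(y_a)$. This sequence is determined by the following data:
\begin{itemize}
\item the set of recording times, with at most $\exp(C\eps^2n\log(1/\eps))$ possibilities;
\item the point $y_0$, with $\rho^{-d}$ possibilities;
\item the other recorded points, with at most $(3L)^{6d\eps^2n}$ possibilities, because each satisfies $|y_a-F(y_{a-1})|\le(L+\frac12)\rho$;
\item the indices $b$, with at most $(n+1)^{n/\ell+1}$ possibilities.
\end{itemize}
By \eqref{eq:scales}, each of these four numbers is at most $L^{\eps n/20}$.
\end{proof}

The second lemma is Yomdin's estimate for curves \cite{Yom}. We include the proof because the order of differentiability has to grow with $n$.

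\begin{lemma}\label{lem:yomdin}
Every cylinder $\mathcal B$ satisfies $\int_{\mathcal B}\|DF^s\|\,dx\le L^{\eps n/5}$.
\end{lemma}

\begin{proof}
Let $r=\lceil20/\eps\rceil$ and $p=2^j$. Since $r<2^{\lfloor j/3\rfloor+1}$, Lemma \ref{lem:derivatives}(ii) bounds the derivatives of $F$ up to order $r$ by $A=2^{C2^jU}$. Hence
\begin{equation}\label{eq:rho}
\rho\,A\,r^r(2L)^p\le1 .
\end{equation}
Call a curve $\psi:[0,1]\to\T^d$ \emph{small} if $\|\psi^{(i)}\|\le\rho$ for $1\le i\le r$. Restrictions of curves to subintervals are always reparametrized affinely by $[0,1]$.

Let $\psi$ be small and let $y\in\T^d$. We claim that the set $\{\tau:|F^p\psi(\tau)-y|\le\rho\}$ is covered by at most $M=(Cr)^{3r}(2L)^{p/r}$ intervals, on each of which $F^p\circ\psi$ is small.

First, $\|(F^a\circ\psi)^{(i)}\|\le(2L)^a\rho$ for $a\le p$ and $1\le i\le r$. Indeed, if this holds for some $a<p$, the chain rule and \eqref{eq:rho} bound the derivatives at the next step by
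\[
L(2L)^a\rho+r^rA\big((2L)^a\rho\big)^2\le(2L)^{a+1}\rho .
\]
In particular, $F^p\circ\psi$ has length at most $\frac14$, so we may work in $\R^d$ with a single lift of $y$.

Cut $[0,1]$ into $\lceil(2L)^{p/r}\rceil$ equal intervals. On each of them, the $r$-th derivative of the reparametrized curve is at most $\rho$. So $F^p\circ\psi-y=P+R$, where $P$ is a polynomial of degree less than $r$ and $\|R^{(i)}\|\le\rho$ for $0\le i\le r$. The set to be covered is contained in $\{\|P\|^2\le(\sqrt d+1)^2\rho^2\}$, which is a union of at most $r$ intervals. On each of these, Markov's inequality for polynomials gives $\|P^{(i)}\|\le C(2r^2)^r\rho$ after reparametrization. A last subdivision into $C(2r^2)^r$ equal parts produces small curves. This proves the claim.

Apply the claim $\lfloor s/p\rfloor$ times, with $y=y_p,y_{2p},\dots$, starting from a segment of length $\rho$ parallel to a coordinate axis. The image under $F^s$ of the part of the segment inside $\mathcal B$ then has length at most $M^{n/p}L^p\rho$. The cylinder lies in a cube of side $2\rho$. Integrating over parallel segments and summing over the $d$ directions, we get
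\[
\int_{\mathcal B}\|DF^s\|\,dx\le(Cr)^{3rn/p}\,(2L)^{n/r}\,L^p\le L^{\eps n/20}\,L^{\eps n/10}\,L^{\eps n/20}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
By the two lemmas and Chebyshev's inequality, the measure in question is at most $nL^{-3\eps n/5}\le\eps$.
\end{proof}

\section{Convergence of finite-time exponents}\label{sec:main}

In this section we prove Theorem \ref{thm:main}. Put
\[
\Delta_n(f)=\Lambda_k^{(n)}(f\circ g)-\Lambda_k^{(2n)}(f\circ g).
\]
We first estimate the mean of $\Delta_n(f)$, then its deviations, and finally the number of maps $f$ that have to be considered.

\begin{proposition}\label{prop:mean}
$\mathbb E_j\,\Delta_n(f)\le C\eps\log L$.
\end{proposition}

\begin{proof}
By invariance of volume, $\Delta_n(f)=\frac1{2n}\int\mathcal D(x)\,dx$, where
\[
\mathcal D(x)=N\big(DF^n(x)\big)+N\big(DF^n(x_{-n})\big)-N\big(DF^{2n}(x_{-n})\big).
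\]
We always have $0\le\mathcal D\le2dn\log L$. The exceptional sets of Propositions \ref{prop:isolated} and \ref{prop:volume} have total measure at most $2\eps$. It is therefore enough to show that $\mathcal D\le C\eps n\log L$ outside them.

If $\|DF^n(x)\|<L^{\eps n}$, this follows from \eqref{eq:N}. Otherwise, let $s\in[1,n]$ be the first time with $\|DF^s(x)\|\ge L^{\eps n}$. Since $x$ is outside the set of Proposition \ref{prop:volume}, we have $x\notin\mathcal R_s$. By Proposition \ref{prop:isolated}(ii), some time $a<s$ is isolated. Both $\|DF^a(x)\|$ and $\|DF^{a+1}(x)\|$ are at most $L^{\eps n+1}$. So \eqref{eq:N} gives
\begin{align*}
N\big(DF^{n-a-1}(x_{a+1})\big)&\ge N\big(DF^n(x)\big)-C\eps n\log L,\\
N\big(DF^{n+a}(x_{-n})\big)&\ge N\big(DF^n(x_{-n})\big)-C\eps n\log L .
\end{align*}
Proposition \ref{prop:isolated}(i) completes the proof.
\end{proof}

\begin{lemma}\label{lem:concentration}
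There is a constant $C_1=C_1(d)$ such that
\[
\mathbb P\big(\Delta_n(f)>C_1\eps\log L\big)\le\exp(-2^{V+1}).
\]
\end{lemma}

\begin{proof}
We use McDiarmid's inequality \cite{McD}: if a function of finitely many independent variables changes by at most $c_q$ when the $q$-th variable is changed, then it exceeds its mean by more than $\tau$ with probability at most $\exp(-2\tau^2/\sum c_q^2)$.

Change one parameter $t_q$ of level $l$. By Lemma \ref{lem:cell}(i), the matrices $DF^n(x)$ and $DF^{2n}(x)$ are unchanged unless one of $x_0,\dots,x_{2n-1}$ lies in $I_q^+$. Such points $x$ have measure at most $2n(8\delta_l)^d$. We may therefore take $c_q=Cn\delta_l^d\log L$. There are $\delta_l^{-d}$ cells of level $l$, so over the levels $\lceil j/2\rceil,\dots,j$ we have
\[
\sum_qc_q^2\le Cn^22^{-dV}(\log L)^2 .
\]
Take $\tau=\eps\log L$. By Proposition \ref{prop:mean}, the event in the statement has $\mathbb P_j$-probability at most $\exp(-c\eps^2n^{-2}2^{dV})$. This is at most $\exp(-2^{V+1})$, by \eqref{eq:scales} and because $d\ge2$. Finally, integrate over the frozen parameters.
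\end{proof}

\begin{lemma}\label{lem:net}
The set of maps that satisfy (H0) with $B=U$ has a subset of at most $\exp(2^{V/2})$ elements which is $2^{-n^2}$-dense in the $C^1$ distance.
\end{lemma}

\begin{proof}
Write a lift of $f$ as $Ax+\phi(x)$, where $A$ is an integer matrix with $\|A\|\le2^U$, and $\phi$ is periodic with mean in $[0,1)^d$. Put $r=2n^2$ and $R=2^{U+1}r$. By \eqref{eq:scales}, $\log R\le CU+C\sqrt V\le n$.

By (H0), the Fourier coefficients satisfy $\|\hat\phi(\xi)\|\le(R/(2\|\xi\|))^r$. So the frequencies with $\|\xi\|>R$ contribute at most $CR^{d+1}2^{-r}\le2^{-n^2}/4$ to the $C^1$ norm.

Record $A$, and record each of the remaining $O(R^d)$ coefficients to precision $2^{-2n^2}$. Each coefficient has size at most $C2^U$. Two maps with the same record are $2^{-n^2}$-close in $C^1$. The logarithm of the number of records is at most $CR^dn^2\le2^{CU+C\sqrt V}\le2^{V/2}$. Choose one map for each record that occurs.
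\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $j\ge3j_0$. Apply Lemma \ref{lem:concentration} to every $k$, to each of the $j+3$ integers
\[
n=2^au_{j+2},\qquad 0\le a\le j+2,
\]
and to every map in the corresponding set given by Lemma \ref{lem:net}. The probability that any of these estimates fails is at most $\exp(-2^{V})$, where $V=u_{\lceil j/2\rceil}$. The sum of these bounds over $j\ge3j_0$ is at most $\exp(-2^u)$. Choose $g$ for which no estimate fails.

If $f$ and $f'$ satisfy (H0) with $B\le U$, the first two derivatives of $f\circ g$ and $f'\circ g$ are at most $2^{CU}$. By the chain rule,
\[
|\Delta_n(f)-\Delta_n(f')|\le2^{CUn}\|f-f'\|_{C^1}.
\]
If $\|f-f'\|_{C^1}\le2^{-n^2}$, this is at most $\eps$, and also $L(f')\le2L(f)$. Hence, for the above values of $n$, we have $\Delta_n(f)\le C2^{-j/4}\log L(f)$ for \emph{every} $f$ that satisfies (H0) with $B\le u_{\lfloor j/3\rfloor}$.

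Under (H1), this applies to all $j\ge J$. Since $u_{j+3}=2^{j+3}u_{j+2}$, the integers $n$ involved are exactly the successive doublings of $u_{J+2}$. Summing the telescoping series, we obtain
\[
\Lambda_k^{(u_{J+2})}(f\circ g)-\Lambda_k(f\circ g)\le C\sum_{j\ge J}(j+3)2^{-j/4}\log L\le C_*2^{-J/5}\log L .
\]
The lower bound in \eqref{eq:main} follows from subadditivity.
\end{proof}

\section{Approximation of smooth conservative maps}\label{sec:approx}

Here we prove Theorem \ref{thm:approx}. We fix a conservative map $f$, and constants may depend on it.

\begin{lemma}\label{lem:smooth}
For all large $u$ there is a map $f_u$ that satisfies (H0) with $B=2u$, and such that $\|f_u-f\|_{C^r}\le C_r2^{-u}$ for every $r$.
\end{lemma}

\begin{proof}
Let $\theta=2^{-u}$. Convolve the periodic part of $f$ with the Gaussian of variance $\theta^2$. The resulting map $f^\theta$ is entire. On the strip $\|y\|\le\theta$ it satisfies $D^rf^\theta(x+iy)=D^rf(x)+O_r(\theta)$ for every $r$.

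We correct $f^\theta$ by Moser's method. Let $\Omega$ be the volume form or the symplectic form. The form $\beta=(f^\theta)^*\Omega-\Omega$ is exact, because $f^\theta$ is homotopic to $f$. It is $O(\theta)$ on the strip, as is each of its derivatives. Its Hodge primitive $\alpha=d^*\Delta^{-1}\beta$ is obtained from $\beta$ by convolution with an integrable kernel, so it satisfies the same bounds.

Define $X_s$ by $\iota_{X_s}(\Omega+s\beta)=-\alpha$ for $0\le s\le1$, and let $\varphi$ be its time-one map. Then $\varphi^*(\Omega+\beta)=\Omega$. So $f_u=f^\theta\circ\varphi$ is conservative, and it is $O(\theta)$-close to $f$ in every $C^r$.

The field $X_s$ is real at real points, and $\|DX_s\|=O(\theta)$ on the strip. Its flow therefore maps the strip of width $\theta/2$ into the strip of width $\theta$. Thus $f_u$ is holomorphic with bounded derivative on the smaller strip. Cauchy's estimates give $\|D^rf_u\|\le(Cr/\theta)^r$.
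\end{proof}

We shall use the avalanche principle of Goldstein and Schlag \cite{GS}, in the form proved by Duarte and Klein \cite[Chapter 2]{DK}. Let $A_1,\dots,A_M$ be invertible matrices. Suppose that the ratio of the second singular value of each $A_l$ to the first is less than $\kappa$, and that $\|A_{l+1}A_l\|>\tau\|A_{l+1}\|\|A_l\|$ for all $l$, where $\kappa\le c\tau^2$. Then
\[
\Big|\log\|A_M\cdots A_1\|+\sum_{l=2}^{M-1}\log\|A_l\|-\sum_{l=1}^{M-1}\log\|A_{l+1}A_l\|\Big|\le CM\kappa/\tau^2 .
\]

\begin{lemma}\label{lem:avalanche}
Let $F_u$ be conservative maps with $\|F_u-f\|_{C^1}=O(2^{-u})$, and let $Q$ be a fixed positive integer. Then $\Lambda_k^{(Qu)}(F_u)\to\Lambda_k(f)$ as $u\to\infty$.
\end{lemma}

\begin{proof}
Fix an integer $M\ge3$ and put $p=\lfloor Qu/M\rfloor$. It is enough to treat $Mp$ iterates. For $a\le2p$, the maps $F_u^a$ and $f^a$ are $O(C^p2^{-u})$-close in $C^1$. If $M$ is large enough, it follows that, uniformly in $x$, the values of $N_k$ on
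\[
DF_u^p(x),\qquad DF_u^p(F_u^px),\qquad DF_u^{2p}(x)
\]
differ by $o(1)$ from the corresponding values for $f$.

Let $\mu_k=\lambda_1+\dots+\lambda_k$ be computed for $f$. This function is $f$-invariant, and $\frac1pN_k(Df^p)\to\mu_k$ in measure. Put $z_l=F_u^{(l-1)p}(x)$ and $A_l=DF_u^p(z_l)$. Each $z_l$ is uniformly distributed. Therefore each of
\[
\tfrac1pN_k(A_l),\qquad \tfrac1pN_k(A_{l+1}),\qquad \tfrac1{2p}N_k(A_{l+1}A_l)
\]
differs from $\mu_k(z_l)$ by a quantity that tends to zero in measure. By induction on $l$, they all converge in measure to $\mu_k(x)$. Any sequence of values of $u$ has a subsequence along which the convergence holds almost everywhere. We work along such a subsequence.

If $\lambda_k(x)>\lambda_{k+1}(x)$, the avalanche principle applies to the matrices $\wedge^kA_l$, with $\kappa$ exponentially small in $p$ and $\tau=e^{-o(p)}$. It gives
\begin{equation}\label{eq:pointwise}
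\tfrac1{Mp}N_k(A_M\cdots A_1)\to\mu_k(x).
\end{equation}
This also holds trivially for $k=0$ and $k=d$.

Between consecutive indices covered so far, $k\mapsto\mu_k(x)$ is affine, while $k\mapsto N_k(A_M\cdots A_1)$ is concave. This gives the lower bound in \eqref{eq:pointwise} for the remaining $k$. The upper bound follows from subadditivity. Bounded convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
The given neighbourhood contains all conservative maps that are sufficiently $C^r$-close to $f$, for some $r$. Fix $j_0\ge j_*$ with $2^{j_0}>r$. For each large $u$, take $f_u$ from Lemma \ref{lem:smooth} and a regularizing $g_u$. Put $F_u=f_u\circ g_u$. By \eqref{eq:small}, $\|F_u-f\|_{C^r}=O(2^{-u})$.

The numbers $L(f_u)$ are bounded. Fix $J\ge3j_0+3$ so large that $C_*2^{-J/5}\log L(f_u)<\eta/2$ for all large $u$. Then (H1) holds with $B=2u$. Moreover, $u_{J+2}=Qu$ with $Q$ independent of $u$. By Theorem \ref{thm:main} and Lemma \ref{lem:avalanche}, $f_*=F_u$ satisfies (i) when $u$ is large. Statement (ii) is Corollary \ref{cor:cont} for the analytic family $\varphi_a\circ f_u$.
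\end{proof}

\section{Coupled standard maps and the proof of Theorem \ref{thm:standard}}\label{sec:standard}

Constants may now depend on $\Phi$. Put
\[
H=D^2\Phi,\qquad F=S_{K,\Phi}\circ g,\qquad \gamma=\sup\|Dg-I\|\le\tfrac1{10},\qquad E_K=\int\log|\det(KH)|\,dx .
\]
By \eqref{eq:sublevel}, $|\det H|^{-\beta}$ is integrable for some $\beta\in(0,1)$. In particular, $E_K$ is finite. Moreover, the critical set
\[
\mathcal C=\{x\in\T^m:\ H(x)\text{ has a singular value less than }K^{-1/2}\}
\]
has measure at most $CK^{-\beta/2}$. The following estimate uses only orbits that avoid $\mathcal C$.

\begin{proposition}\label{prop:finite}
If $K$ is large and $n\le K^{\beta/4}$, then $|\Lambda_m^{(n)}(F)-E_K|\le C\gamma+K^{-\beta/5}$.
\end{proposition}

\begin{proof}
We have
\[
DS_{K,\Phi}=\begin{pmatrix}KH+2I&-I\\ I&0\end{pmatrix},
\]
so $\|\wedge^mDS_{K,\Phi}\|\le K^m(|\det H|+C/K)$. Using subadditivity and $\log(1+y)\le y^\beta/\beta$, we get
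\[
\Lambda_m^{(n)}(F)\le\Lambda_m^{(1)}(F)\le E_K+CK^{-\beta}+C\gamma .
\]

For the lower bound, consider an $m$-plane $\{(v,Wv)\}$ with $\|W\|\le1$. The matrix $Dg$ maps it to the graph of some $W'$ with $\|W'\|\le2$, and multiplies the first component by $I+O(\gamma)$. Over a point outside $\mathcal C$, the matrix $DS_{K,\Phi}$ then multiplies the first component by
\[
KH+2I-W'=KH\big(I+O(K^{-1/2})\big).
\]
The new plane is the graph of the inverse of this matrix, which has norm at most $1$.

For $z\in\T^{2m}$, let $\xi_a$ be the first component of $g(F^az)$. If $\xi_0,\dots,\xi_{n-1}\notin\mathcal C$, then starting with $W=0$ we obtain
\[
N_m(DF^n(z))\ge\sum_{a<n}\log|\det(KH(\xi_a))|-Cn(\gamma+K^{-1/2}).
\]
For the other points $z$, the same inequality holds after subtracting $Cn\log K$ on the right, because $N_m\ge0$. Each $\xi_a$ is uniformly distributed, so these points have measure at most $CnK^{-\beta/2}\le CK^{-\beta/4}$. Integration over $z$ gives the lower bound.
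\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coupled}]
The map $S_{K,\Phi}$ satisfies (H0) with $B=C\log K$, and $L\le CK$. Assume that $u\le K^{\beta/8}$, and take $J=\lfloor\sqrt{(\beta/8)\log_2K}\rfloor$. For $K\ge K_1(\Phi,j_0)$ we have $J\ge3j_0+3$ and $u_{\lfloor J/3\rfloor}\ge2^{\lfloor J/3\rfloor}\ge B$. So (H1) holds. Moreover,
\[
n=u_{J+2}\le2^{J^2}u\le K^{\beta/4}.
\]
Since $h=\Lambda_m$, Theorem \ref{thm:main} and Proposition \ref{prop:finite} give
\[
|h(F)-E_K|\le C\gamma+K^{-\beta/5}+C2^{-J/5}\log K\le C\gamma+e^{-c\sqrt{\log K}} .
\]
All exponents are at most $\log L\le\log K+C$. Hence
\[
\int(\log L-\lambda_m)\le m\log L-\Lambda_m(F)\le C .
\]
By Chebyshev's inequality, $\lambda_m\ge\frac12\log K$ outside a set of measure $C/\log K$. The exponents of a symplectic map are symmetric about zero, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:standard}]
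Take $m=1$ and $\Phi(x)=-\cos(2\pi x)/(4\pi^2)$. Then $S_{K,\Phi}=S_K$, and
\[
E_K=\int_0^1\log|K\cos(2\pi x)|\,dx=\log(K/2).
\]
Let $u=4$. By \eqref{eq:small}, if $j_0$ is large, then every $g$ of Definition \ref{def:g} belongs to $\mathcal U$ and satisfies $C\gamma\le\eta/2$. By Theorem \ref{thm:main}, we can choose $g$ regularizing. Continuity of the entropy is Corollary \ref{cor:cont}. For large $K_0$, Theorem \ref{thm:coupled} gives (i) and the first assertion of (ii).

On the set where $\lambda_1>0$, area has countably many ergodic components \cite{Pes}. They are non-atomic and have non-zero exponents. By Katok's theorem \cite{Kat}, the support of such a measure lies in the closure of the set of hyperbolic periodic points with transverse homoclinic points. Each of these periodic points belongs to a horseshoe.
\end{proof}

\end{document}
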